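\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\cf}{{\bf c}}

\title{On the Universality of Hodge Loci\\ of Projective Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper asks which varieties, and which families of hypersurfaces, can be cut out by the condition that one rational cohomology class stays of type $(p,p)$. Let
\[ X_f=\{f=0\}\subset{\bf P}^{N-1} \]
be a smooth hypersurface of degree $d\ge3$. By the theorem of Griffiths \cite{griff}, extended to toric varieties by Batyrev and Cox \cite{BC}, the primitive Hodge components of $X_f$ are graded pieces of the Jacobian ring $R(f)$, and $R(f)_d$ is the tangent space to its moduli. If $\lambda$ is a primitive Hodge class on $X_f$, the deformations of $X_f$ along which $\lambda$ remains a Hodge class form an analytic scheme, the {\em Hodge locus} of $\lambda$. It is algebraic \cite{CDK}, and the Hodge conjecture predicts that it is defined over $\Qb$. General references are \cite{BKU,KOU,voisin.book,voisin.abs}.

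We show that there is no further restriction, in any fixed degree $d\ge3$. Every germ of a scheme of finite type over $\Qb$ is isomorphic to the Hodge locus of a single class on a smooth hypersurface of degree $d$. No smooth factor has to be added. More precisely, any family $g$ of nonsingular forms of degree $d$ over $\Qb$ becomes, locally, exactly a Hodge locus after one adds to it a suitable family $h$ of forms in new variables (Theorem \ref{main}). It follows, for instance, that every irreducible variety over $\Qb$ is birational to a component of the Hodge locus in a moduli space of cubic hypersurfaces. When the family is a point, we obtain an analogue of Belyi's theorem \cite{belyi}: a nonsingular form can be defined over $\Qb$ if and only if it is a direct summand of a form which carries a rigid absolute Hodge class.

Non-reduced Hodge loci of surfaces were studied by Maclean \cite{maclean}. In higher dimension, singular and non-reduced examples, mostly attached to two linear cycles or to joins of cycles, are due to Movasati \cite{mov1,mov2}, Kloosterman \cite{klo1,klo2}, and Duque Franco and Villaflor \cite{DV}. Pathologies of a different kind, for rational variations of Hodge structure, appear in \cite{BL}. Our models are the universality theorems of Mn\"ev \cite{mnev} and Vakil \cite{vakil}, which hold up to smooth factors. From them we take the idea, going back to von Staudt, of building an equation out of additions and multiplications. We also use the product formula of Sebastiani and Thom \cite{ST}, whose effect on Hodge classes is worked out in \cite{DV}, and the linear form on $R(f)$ attached to a Hodge class, as in \cite{otw}. The new point is that the passage from $g$ to $g+l^d$, with $l$ linear, can be expressed by Hodge classes. This passage is a Schiffer variation in the sense of \cite{voisin.schiffer}.

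The paper is arranged as follows.
\medskip

{\em Sections 1 and 2.} We write the equations of a Hodge locus in terms of exponential integrals. We then show that finitely many Hodge conditions on finitely many hypersurfaces can be replaced by one Hodge class on one hypersurface.

{\em Sections 3 and 4.} Using two determinants of periods, we construct a form whose Hodge structure sees both $g$ and $g+l^d$. This leads to a class of diagrams whose solution spaces are Hodge loci.

{\em Sections 5 and 6.} We perform arithmetic with these diagrams and prove the main theorem.

{\em Section 7.} We show that our classes are absolute Hodge, and we give the applications to fields of definition and to birational types.

\section{Periods and Hodge loci}

Fix $d\ge3$. A {\em form} is a homogeneous complex polynomial of degree $d$. It is {\em nonsingular} if the origin is its only critical point, and $U_N$ is the space of nonsingular forms in $N$ variables. We write $f\oplus f'$ for the sum of two forms in disjoint sets of variables. Forms are {\em equivalent} if they differ by a linear change of variables.

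For $f\in U_N$, let $J(f)$ be the Jacobian ideal, $R(f)$ the Jacobian ring, and $\sigma(f)=N(d-2)$. By Macaulay's theorem, $R(f)_{\sigma(f)}$ is a line and multiplication into it is a perfect pairing.

\begin{defi}
{\rm Let $\Def(f)$ be the germ at $f$ of an affine space complementary to $J(f)_d$. No nonzero linear vector field kills $f$, so
\[ (U_N,f)\cong (GL_N,1)\times\Def(f). \]
Thus a family of forms through $f$ has a {\em classifying map} to $\Def(f)$. The tangent space of $\Def(f)$ is $R(f)_d$. For $N\ge5$, $\Def(f)$ is the Kuranishi space of $X_f$.}
\end{defi}

\begin{defi}
{\rm (cf.\ \cite{pham}) Put $H(f)=\widetilde H_{N-1}(\{{\rm Re}\,f>0\},\Q)$. This is the reduced homology of the Milnor fibre $\{f=1\}$. For $\gamma\in H(f)$ and a polynomial $P$, the {\em period}
\[ \int_\gamma P\,e^{-f} \]
is the integral of $Pe^{-f}dx_1\wedge\cdots\wedge dx_N$ over the real cone on a cycle representing $\gamma$.}
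\end{defi}

The same cone serves for all forms near $f$. Hence the spaces $H(f)$ form a local system on $U_N$, and periods are holomorphic and may be differentiated under the integral sign. The integrals still converge if we add to $f$ any polynomial of lower degree, and integration by parts is valid. The product of two cones gives $\gamma\times\gamma'\in H(f\oplus f')$, with
\begin{equation}
\int_{\gamma\times\gamma'}PP'\,e^{-f-f'}=\int_\gamma P\,e^{-f}\int_{\gamma'}P'\,e^{-f'}.
\label{fubini}
\end{equation}

\begin{exam}
\label{fermat}
{\rm Let $E=x_1^d+\cdots+x_N^d$ be the Fermat form. For $0\le k\le d-2$ put $e_k=\sum_{\zeta\in\mu_d}\zeta^{-k-1}[\zeta]\in H(x^d)\otimes\C$. For $\alpha\in\{0,\dots,d-2\}^N$ put $e_\alpha=e_{\alpha_1}\times\cdots\times e_{\alpha_N}$. These classes are linearly independent eigenvectors of $\mu_d^N$. Euler's integral for the Gamma function shows that
\[ \int_{e_\alpha}x^\beta e^{-E}\ne0\quad\Longleftrightarrow\quad\beta\equiv\alpha \pmod d. \]
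The span of a set of $e_\alpha$ is defined over $\Q$ if the corresponding set of vectors $(\alpha_i+1)\in({\bf Z}/d)^N$ is stable under $({\bf Z}/d)^*$.}
\end{exam}

\begin{defi}
{\rm Let $N\ge4$ be even, and let $\gamma\in H(f)$ be invariant under the scalars $\mu_d$. The {\em Hodge ideal} $I(\gamma)$ is the ideal on the germ $(U_N,f)$ generated by the functions
\[ f'\mapsto\int_\gamma P\,e^{-f'},\qquad \deg P<\sigma(f)/2. \]
It is pulled back from $\Def(f)$. We call $\gamma$ a {\em Hodge class} on $f$ if $\gamma\ne0$ and these functions vanish at $f$. In this case the subspace of $\Def(f)$ defined by $I(\gamma)$ is the {\em Hodge locus} of $\gamma$. The {\em symbol} $[\gamma]$ is the linear form on polynomials which equals $P\mapsto\int_\gamma Pe^{-f}$ in degree $\sigma(f)/2$ and is zero in all other degrees.}
\end{defi}

\begin{rem}
\label{usual}
{\rm These are the usual notions. Write $N=2p+2$. Since $\{f=1\}/\mu_d={\bf P}^{N-1}\setminus X_f$, the tube map identifies $H(f)^{\mu_d}$ with the primitive cohomology $PH^{2p}(X_f,\Q)$. For invariant $\gamma$ and homogeneous $P$, the period vanishes unless $\deg P+N=kd$ for an integer $k$. In that case radial integration gives
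\[ \int_\gamma P\,e^{-f}=\frac{(k-1)!}{d}\int\frac{P\,\Omega}{f^k}, \]
where $\Omega$ is the Euler form and the second integral is over the image of the cycle in ${\bf P}^{N-1}\setminus X_f$. By Griffiths' theorem (\cite{griff}; see also \cite[\S10]{BC}), the residues of the forms with pole order at most $k$ span $F^{2p+1-k}PH^{2p}$. The inequality $\deg P<\sigma(f)/2$ means $k\le p$. So $I(\gamma)$ defines the scheme on which $\gamma$ is orthogonal to $F^{p+1}$, as in \cite[\S5.3]{voisin.book}. A nonzero class of type $(p,p)$ is not orthogonal to $F^p$, so the symbol of a Hodge class is nonzero.}
\end{rem}

Integration by parts shows that the symbol of a Hodge class vanishes on $J(f)$. If $P$ is homogeneous of degree less than $\sigma(f)/2$ and $Q$ is a form, then
\begin{equation}
\frac{d}{dt}\Big|_{t=0}\int_\gamma P\,e^{-f-tQ}=-[\gamma](PQ).
\label{deriv}
\end{equation}
Indeed, both sides vanish unless $\deg P=\sigma(f)/2-d$. Thus the tangent space of the Hodge locus consists of the $Q\in R(f)_d$ with $[\gamma](PQ)=0$ for all $P$.

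\begin{lem}
\label{product}
If $\gamma,\gamma'$ are Hodge classes on $f,f'$, then $\gamma\times\gamma'$ is a Hodge class with symbol $[\gamma]\otimes[\gamma']$. The restriction of its Hodge ideal to $\Def(f)\times\Def(f')$ is $I(\gamma)+I(\gamma')$.
\end{lem}

\proof In (\ref{fubini}), if $\deg P+\deg P'<(\sigma(f)+\sigma(f'))/2$, then one of the two factors is a generator of $I(\gamma)$ or of $I(\gamma')$. Conversely, choose $P'$ homogeneous with $[\gamma'](P')\ne0$. Then the second factor is a unit, and we obtain every generator of $I(\gamma)$. The same applies to $I(\gamma')$. The formula for the symbol also follows from (\ref{fubini}). \qed

\begin{lem}
\label{diagonal}
Let $f\in U_N$ with $N\ge3$. There is a Hodge class $\delta_f$ on $f(x)-f(x')$ with the following properties.
\begin{enumerate}
\item Its symbol is $P\mapsto\rho(P(x,x))$ for a nonzero linear form $\rho$ on $R(f)_{\sigma(f)}$.
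\item The pull-back of $I(\delta_f)$ to $\Def(f)\times\Def(f)$ by $(f',f'')\mapsto f'\oplus(-f'')$ is the ideal of the diagonal.
\end{enumerate}
\end{lem}

\proof Let $\delta_f$ be the primitive part of the class of the linear space $\{x=x'\}$. It is nonzero, since otherwise this linear space would have self-intersection $1/d$. It stays a Hodge class when we add a form vanishing on $\{x=x'\}$. Since $\sigma(f)\ge d$, formula (\ref{deriv}) shows that the symbol kills the ideal of $\{x=x'\}$. It also kills the Jacobian ideal, and this gives the first property.

The ideal in the second property vanishes on the diagonal. By (\ref{deriv}), its linear parts include the functions
\[ (Q',Q'')\mapsto\rho(P\cdot(Q'-Q'')),\qquad P\in R(f)_{\sigma(f)-d}. \]
By Macaulay's theorem these span the conormal space of the diagonal. \qed

\section{Replacing several Hodge classes by one}

Let $f_1,\dots,f_r$ be nonsingular forms, each in at least three variables, and put $D=\prod_i\Def(f_i)$.

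\begin{defi}
{\rm A {\em Hodge condition} on $D$ is a Hodge class on a form
\[ \bigoplus_{i\in A}f_i\oplus\bigoplus_{j\in B}(-f_j),\qquad A,B\subset\{1,\dots,r\}. \]
Its Hodge ideal pulls back to an ideal on $D$. A closed subspace $Y\subset D$ is {\em Hodge-definable} if its ideal is a finite sum of such ideals.}
\end{defi}

\begin{theo}
\label{single}
Let $Y\subset D$ be Hodge-definable, and put
\[ f=\bigoplus_{i=1}^r\bigl(f_i\oplus(-f_i)\bigr)^{\oplus d}. \]
Then there are a Fermat form $E$ and a Hodge class $\lambda$ on $f\oplus E$ such that the natural map $D\to\Def(f\oplus E)$ takes $Y$ isomorphically onto the Hodge locus of $\lambda$.
\end{theo}

We first show that finitely many classes on $f$ suffice.

\begin{lem}
\label{several}
There are Hodge classes $\gamma_1,\dots,\gamma_e$ on $f$, with $e\ge2$, such that:
\begin{enumerate}
\item the intersection of their Hodge loci in $\Def(f)$ is the isomorphic image of $Y$;
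\item if $Q\in R(f)$ is nonzero and homogeneous of degree less than $d$, then $[\gamma_j](PQ)\ne0$ for some $j$ and $P$.
\end{enumerate}
\end{lem}

\proof Denote by $x^\pm_{i,a}$, $1\le a\le d$, the block of variables of the $a$-th copy of $\pm f_i$. Choose permutations $\pi_i$ of $\{1,\dots,d\}$ and elements $\zeta_{i,a}\in\mu_d$, and consider the linear space
\[ x^-_{i,\pi_i(a)}=\zeta_{i,a}\,x^+_{i,a}\qquad\hbox{for all }i,a. \]
It determines a product $\delta_{\pi,\zeta}$ of classes as in Lemma \ref{diagonal}, and a surjective restriction map
\[ {\rm res}_{\pi,\zeta}:R(f)\to\bigotimes_iR(f_i)^{\otimes d}. \]
By Lemmas \ref{product} and \ref{diagonal} and Macaulay's theorem, we have $[\delta_{\pi,\zeta}](PQ)=0$ for all $P$ if and only if ${\rm res}_{\pi,\zeta}(Q)=0$.

Suppose that $Q$ is homogeneous of degree at most $d$ and is killed by every ${\rm res}_{\pi,\zeta}$. Write $Q=\sum Q_k$, where $k=(k^\pm_{i,a})$ records the degree in each block. Fix $k$ with all entries less than $d$. At most $d$ entries are positive, so we can choose the $\pi_i$ such that no two blocks of positive degree are matched. Then ${\rm res}_{\pi,\zeta}$ is injective on the part of $R(f)$ of multidegree $k$.

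Now take the component of ${\rm res}_{\pi,\zeta}(Q)$ of multidegree $(k^+_{i,a}+k^-_{i,\pi_i(a)})$. In this component, take the part which depends on $\zeta$ through the character $\prod\zeta_{i,a}^{k^-_{i,\pi_i(a)}}$. The entries of the multidegree are less than $d$, so only $Q_k$ contributes. Hence $Q_k=0$. This proves the second assertion.

If $\deg Q=d$, it follows that $Q$ is a sum of elements $Q^\pm_{i,a}\in R(f_i)_d$, each involving one block. The restrictions give $Q^+_{i,a}+Q^-_{i,b}=0$ for all $a,b$. So $Q$ is tangent to the image of $D\to\Def(f)$. This map is a closed embedding, and its image lies in the Hodge locus of every $\delta_{\pi,\zeta}$. Since $D$ is smooth, it equals the intersection of these loci.

Finally, let $\gamma$ be one of the Hodge conditions defining $Y$. Place it on the blocks $x^+_{i,1}$ $(i\in A)$ and $x^-_{j,1}$ $(j\in B)$. Multiplication of all variables by a $d$-th root of $-1$ carries it to a class $\gamma'$ on the blocks $x^-_{i,2}$ $(i\in A)$ and $x^+_{j,2}$ $(j\in B)$, which defines the same ideal on $D$. The remaining blocks can be paired off and given classes $\delta_{f_i}$. By Lemma \ref{product}, the product of all these classes is a Hodge class on $f$ which defines the same ideal on $D$ as $\gamma$. We add these products to the list of the $\delta_{\pi,\zeta}$. \qed

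\noindent{\bf Proof of Theorem \ref{single}.} Put $n=de$ and let $E=\sum u_q^d$, with one variable for each $q\in{\bf F}_2^n$. Write the dual of ${\bf F}_2^n$ as $K_1\oplus\cdots\oplus K_e$ with $\dim K_j=d$. Let ${\cal M}_j$ be the set of monomials
\[ \prod_{\kappa(q)=0}u_q^{t-1}\prod_{\kappa(q)=1}u_q^{d-t-1},\qquad 0\ne\kappa\in K_j,\quad 0<t<d,\quad\gcd(t,d)=1. \]
They have degree $\sigma(E)/2$. By Example \ref{fermat}, the span of the corresponding $e_\alpha$ is defined over $\Q$. A rational element $\theta_j$ of this span with all coordinates nonzero is a Hodge class, and $[\theta_j]$ is nonzero on a monomial exactly when that monomial lies in ${\cal M}_j$. We need two facts.

\begin{description}
\item[{\rm (i)}] Every monomial of degree at most $d$ with exponents at most $d-2$ divides an element of each ${\cal M}_j$. Indeed, its support has at most $d$ points, so some nonzero $\kappa\in K_j$ is constant on the support. Take $t=d-1$ or $t=1$.
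\item[{\rm (ii)}] For two different pairs $(\kappa,t)$, the exponents differ in at least $2^{n-1}>2d$ variables. This follows from $t-1\ne d-t-1$ and the linear independence of two distinct nonzero linear forms over ${\bf F}_2$.
\end{description}

Put $\lambda=\sum_j\gamma_j\times\theta_j$. We may take $\Def(f\oplus E)=\Def(f)\times(W,0)$, where
\[ W\cong\bigoplus_{M'}R(f)_{d-\deg M'}\cdot M' \]
and $M'$ runs over the nonconstant monomials as in (i). Let $\mathfrak a$ be the ideal of $\Def(f)\times0$, and let $\mathfrak m$ be the maximal ideal.

Fix $M'$ and $j$, and choose $M\in{\cal M}_j$ divisible by $M'$. For $P$ of degree $\sigma(f)/2-d+\deg M'$, the period of $P\cdot M/M'$ on $\lambda$ belongs to $I(\lambda)$. It also belongs to $\mathfrak a$, by (\ref{fubini}), because $\deg(M/M')<\sigma(E)/2$. By (\ref{deriv}), its derivative in a direction $QM''\in W$ is
\[ -\sum_i[\gamma_i](PQ)\,[\theta_i](M''M/M'). \]
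By (ii), this is zero if $M''\ne M'$, and it equals $-[\gamma_j](PQ)[\theta_j](M)$ if $M''=M'$. By the second assertion of Lemma \ref{several}, these linear forms span $W^*=\mathfrak a/\mathfrak m\mathfrak a$. Nakayama's lemma gives $\mathfrak a\subset I(\lambda)$.

Modulo $\mathfrak a$, the generators of $I(\lambda)$ are the functions
\[ f'\mapsto\sum_j\int_{\gamma_j}P\,e^{-f'}\int_{\theta_j}P'\,e^{-E},\qquad \deg P+\deg P'<\frac{\sigma(f)+\sigma(E)}2. \]
Such a function is zero unless $\deg P'\ge\sigma(E)/2$, so it lies in $\sum I(\gamma_j)$. Taking $P'\in{\cal M}_j$, we obtain all generators of $I(\gamma_j)$. The theorem now follows from the first assertion of Lemma \ref{several}. \qed

\section{Determinants of periods and Schiffer variations}

We start from the Dwork polynomial with one term removed,
\[ \phi(w,y)=w_1^d+\cdots+w_{d-1}^d-d\,y\,w_1\cdots w_{d-1}. \]
It is invariant under the group $G=\{\zeta\in\mu_d^{d-1}:\prod\zeta_i=1\}$, which has order $d^{d-2}$.

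The critical points of $\phi(\cdot,1)$ are the origin, with value $0$, and the points of $G\subset\C^{d-1}$, with value $-1$. Indeed, if one coordinate of a critical point vanishes, then they all do. Otherwise $w_i^d=\prod_jw_j$ for all $i$, which forces $\prod_jw_j=1$. The Hessian at $(1,\dots,1)$ is $d(d\,{\rm Id}-{\bf 1})$, where ${\bf 1}$ is the square matrix of size $d-1$ with all entries $1$. It is invertible. So the algebra
\[ A=\C[w]/\langle\partial_{w_i}\phi(w,1)\rangle \]
is the product of a local algebra and the algebra of functions on $G$. The monomials $w^\alpha$, $\alpha\in\{0,\dots,d-2\}^{d-1}$, form a basis of $A$.

Let $B_0$ be the set of all these $\alpha$. Let $B_1$ be the set of the $\alpha=(k,\dots,k)$, which correspond to the $G$-invariant monomials. Put $\tau_0=d^{d-2}$ and $\tau_1=1$. The next lemma is an instance of the principle that a determinant of periods is governed by critical values (compare \cite{varchenko}). We need it together with a bound on degrees.

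\begin{lem}
\label{wronskian}
Let $\epsilon\in\{0,1\}$ and $\rho=|B_\epsilon|$, and put $\phi_\rho=\sum_{j=1}^\rho\phi(w^{(j)},y)$. There is a class $\omega_\epsilon\in H(\phi_\rho(\cdot,0))$, on which $\mu_d$ acts by $\pm1$, such that for every polynomial $P$ in $w^{(1)},\dots,w^{(\rho)}$,
\[ \int_{\omega_\epsilon}P\,e^{-\phi_\rho}=P^\sharp(y)\,e^{\tau_\epsilon y^d}. \]
Here $P^\sharp$ is a polynomial of degree at most $\deg P-\rho(d-1)(d-2)/2$. For some $P$ of degree $\rho(d-1)(d-2)/2$ it is a nonzero constant.
\end{lem}

\proof Let $\gamma_1,\dots,\gamma_\rho$ be a rational basis of the span of the $e_\alpha$, $\alpha\in B_\epsilon$. Put
\[ \omega_\epsilon=\sum_\pi{\rm sgn}(\pi)\,\gamma_{\pi(1)}\times\cdots\times\gamma_{\pi(\rho)}. \]
The group $\mu_d$ acts on it by a rational determinant of finite order, hence by $\pm1$.

Integration by parts gives the following congruence, modulo polynomials all of whose periods against $e^{-\phi}$ vanish:
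\[ w_i^{d-1}Q\equiv y\,Q\prod_{j\ne i}w_j+\frac1d\,\frac{\partial Q}{\partial w_i}. \]
It preserves $G$-characters and lowers the degree in $w$. The first term preserves the total degree in $(w,y)$, and the second lowers it by $d$. Thus every monomial $P$ is congruent to $\sum_\alpha c_\alpha(y)w^\alpha$, where only monomials $w^\alpha$ with the $G$-character of $P$ occur. Each $c_\alpha$ is a combination of the powers
\[ y^{\deg P-|\alpha|-kd},\qquad k\ge0, \]
with nonnegative exponent. The terms with $k=0$ give the expansion of $P$ in $A$. If $\alpha\notin B_\epsilon$, the periods of $w^\alpha$ on the $\gamma_i$ vanish by $G$-invariance.

Put $W(y)=\det\bigl(\int_{\gamma_i}w^\alpha e^{-\phi}\bigr)_{i,\,\alpha\in B_\epsilon}$. By Example \ref{fermat}, $W(0)\ne0$. For monomials $P_1,\dots,P_\rho$, we get
\[ \int_{\omega_\epsilon}\prod_jP_j(w^{(j)})\,e^{-\phi_\rho}=\det\Bigl(\int_{\gamma_i}P_j\,e^{-\phi}\Bigr)=\det(c_{j,\alpha}(y))\,W(y). \]
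The first factor on the right has degree at most $\sum\deg P_j-\sum_{B_\epsilon}|\alpha|$. It equals $1$ when the $P_j$ are the $w^\alpha$. Since $B_\epsilon$ is stable under $(\alpha_i)\mapsto(d-2-\alpha_i)$, we have $\sum_{B_\epsilon}|\alpha|=\rho(d-1)(d-2)/2$.

It remains to compute $W$. Differentiation in $y$ multiplies the integrand by $d\,w_1\cdots w_{d-1}$. In the expansion of $w_1\cdots w_{d-1}\cdot w^\alpha$, the coefficient of $w^\alpha$ has only the term with $k=0$. Hence $W'=d\,\tau\,y^{d-1}W$, where $\tau$ is the trace of $w_1\cdots w_{d-1}$ on $A$ if $\epsilon=0$, and on $A^G$ if $\epsilon=1$. This element is nilpotent on the local factor and equals $1$ on $G$. So $\tau=\tau_\epsilon$ and $W=W(0)e^{\tau_\epsilon y^d}$. \qed

The ratios $\tau_\epsilon/|B_\epsilon|$ are different for $\epsilon=0$ and $\epsilon=1$. So the same number of copies of $\phi$ can produce two different exponential factors. Put
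\[ m=2(d-1)^{d-1},\qquad a=2d^{d-2},\qquad b=2(d-1)^{d-2}. \]
Then $b<a\le m$, the last inequality being $|G|\le\dim A$. Let $\beta>0$ satisfy $\beta^d=1/(a-b)$.

\begin{defi}
{\rm With $z=(w^{(1)},\dots,w^{(m)})$, put
\[ \Phi(z,y)=\sum_{j=1}^m\phi(w^{(j)},\beta y)+a\beta^dy^d. \]
Let $C=\{(a-j)/(a-b):0\le j\le m\}$ be the set of critical values of $\Phi(\cdot,1)$. It contains $0$ and $1$.}
\end{defi}

The form $\Phi(\cdot,0)$ is a Fermat form in an even number of variables. Put $s=\sigma(\Phi(\cdot,0))/2$. Let $\nu_0$ be the product of two copies of $\omega_0$, and let $\nu_1$ be the product of $b$ copies of $\omega_1$. Both lie in $H(\Phi(\cdot,0))$ and are $\mu_d$-invariant. Lemma \ref{wronskian} gives, for $\epsilon=0,1$,
\begin{equation}
\int_{\nu_\epsilon}P(z)\,e^{-\Phi(z,y)}=P^\sharp(y)\,e^{-\epsilon y^d},\qquad\deg P^\sharp\le\deg P-s.
\label{switch}
\end{equation}
Here $P^\sharp$ depends on $\epsilon$, and $P^\sharp=1$ for some $P$ of degree $s$.

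\begin{prop}
\label{schiffer}
Let $f(x)$ be a form and $l(x)$ a linear function such that $f+c\,l^d$ is nonsingular for all $c\in C$.
\begin{enumerate}
\item The form $\widetilde f=f(x)+\Phi(z,l(x))$ is nonsingular.
\item Let $\epsilon\in\{0,1\}$, and let $\gamma$ be a Hodge class on $f+\epsilon l^d$. Then there is a Hodge class $\widetilde\gamma$ on $\widetilde f$ such that $I(\gamma)$ and $I(\widetilde\gamma)$ have the same pull-back to the germ at $(f,l)$ of the space of pairs.
\end{enumerate}
\end{prop}

\proof Let $(x,z)$ be a critical point of $\widetilde f$. If $l(x)=0$, then $z=0$, and $x$ is a critical point of $f$, so $x=0$. If $l(x)\ne0$, then $z/l(x)$ is a critical point of $\Phi(\cdot,1)$ with some value $c\in C$. Euler's formula gives $\partial_y\Phi=d\,c\,l(x)^{d-1}$ there. So $x$ is a nonzero critical point of $f+c\,l^d$, which is impossible.

The pairs satisfying the hypothesis form a Zariski open subset of a vector space, and this subset contains $(f,0)$. Choose a path in it from $(f,0)$ to $(f,l)$. Transport $\gamma$ backwards to $\gamma_0\in H(f)$, and transport $\gamma_0\times\nu_\epsilon$ forwards to $\widetilde\gamma\in H(\widetilde f)$. This class is $\mu_d$-invariant. For $(f',l')$ near $(f,0)$, Fubini's theorem and (\ref{switch}) give
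\[ \int_{\gamma_0\times\nu_\epsilon}Q(x)P(z)\,e^{-f'-\Phi(z,l')}=\int_{\gamma_0}Q(x)\,P^\sharp(l'(x))\,e^{-f'-\epsilon l'^d}. \]
By analytic continuation, the same identity holds near $(f,l)$ with $\widetilde\gamma$ and $\gamma$.

If $\deg Q+\deg P<\sigma(f)/2+s$, then $Q\cdot P^\sharp(l')$ has degree less than $\sigma(f)/2$. This gives one inclusion between the ideals. A choice of $P$ of degree $s$ with $P^\sharp=1$ gives the other inclusion, and shows that $\widetilde\gamma\ne0$. \qed

\section{Configurations and diagrams}

\begin{defi}
{\rm A {\em configuration} $\cf=(g;l_1,\dots,l_k)$ consists of a form $g(x)$ and $k\ge0$ linear functions $l_i(x)$. It is {\em admissible} if $g+\sum c_il_i^d$ is nonsingular for all $c_1,\dots,c_k\in C$. If $k=0$, we also require at least three variables. We attach to $\cf$ the form
\[ F_\cf=g(x)+\sum_{i=1}^k\Phi(z^{(i)},l_i(x)). \]
An {\em isomorphism} of configurations is a linear change of variables, together with a permutation of the $l_i$ and their multiplication by $d$-th roots of unity, which takes one configuration to the other.}
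\end{defi}

If $\cf$ is admissible, then $F_\cf$ is nonsingular, by Proposition \ref{schiffer} and induction on $k$. We define $\Def(\cf)$, as before, to be the germ of a slice for the linear changes of $x$ in the space of configurations. An isomorphism of configurations induces an isomorphism of these germs and a compatible equivalence of the attached forms. Direct sums are defined in the obvious way, and $F_{\cf\oplus\cf'}=F_\cf\oplus F_{\cf'}$.

Let $\Gamma$ be the finite group of symmetries of $\Phi$ generated by $G^m$, the permutations of the variables within each $w^{(j)}$, and the permutations of the $w^{(j)}$. Then $\Gamma^k$ acts on $\Def(F_\cf)$.

\begin{lem}
\label{fixed}
For admissible $\cf$, the map $\Def(\cf)\to\Def(F_\cf)$ is an isomorphism onto the fixed locus of $\Gamma^k$.
\end{lem}

\proof The map lands in the fixed locus, and its source is smooth. So it suffices to show that its differential is an isomorphism onto $R(F_\cf)_d^{\Gamma^k}$.

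A monomial in $w$ is $G$-invariant exactly when its exponents are all congruent modulo $d$. Since $2(d-1)>d$, every $\Gamma^k$-invariant form can be written uniquely as
\[ g'(x)+\sum_il_i'(x)\,\Pi_i+\sum_ia_iE_i. \]
Here $\Pi_i$ is the sum of the $m$ products $w_1\cdots w_{d-1}$ in the variables $z^{(i)}$, and $E_i$ is the Fermat form in $z^{(i)}$.

The coordinates of $z$ have distinct nontrivial characters under $G^m$, and $\Gamma$ permutes them transitively. Hence the invariant linear vector fields are spanned by those in $x$ and by the Euler fields of the $z^{(i)}$. The $i$-th Euler field takes $F_\cf$ to $dE_i-d(d-1)\beta\,l_i\Pi_i$, so these fields exactly eliminate the terms $a_iE_i$.

The remaining invariant forms correspond bijectively to the first-order variations of $\cf$. Dividing by the vector fields in $x$ gives the tangent space of $\Def(\cf)$. \qed

\begin{defi}
{\rm Let $I,K\subset\{1,\dots,k\}$ be disjoint. The {\em reduction} of $\cf$ which {\em adds} $I$ and {\em keeps} $K$ is
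\[ \cf'=\Bigl(g+\sum_{i\in I}l_i^d;\ (l_i)_{i\in K}\Bigr). \]
A {\em diagram} consists of admissible configurations $\cf_1,\dots,\cf_r$, its {\em vertices}, and finitely many arrows. An {\em arrow} is an isomorphism between a reduction $\cf'$ of a vertex $\cf_i$ and a direct sum of one or more distinct vertices, possibly including $\cf_i$.

Each arrow gives two maps $\prod_j\Def(\cf_j)\to\Def(\cf')$, one by reduction and one by direct sum. The {\em solution space} of the diagram is the closed subspace of $\prod_j\Def(\cf_j)$ on which the two maps agree for every arrow.}
\end{defi}

\begin{theo}
\label{diagram}
The solution space of a diagram is Hodge-definable in $\prod_j\Def(F_{\cf_j})$.
\end{theo}

\proof Let $\cf$ be a vertex. Apply an element of $\Gamma^k$ to one of the two sets of variables in $\delta_{F_\cf}$. By Lemma \ref{diagonal}, the resulting Hodge condition defines the fixed locus of that element. By Lemma \ref{fixed}, these conditions together cut out $\prod_j\Def(\cf_j)$.

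Now consider an arrow $\cf'\cong\bigoplus_{j\in B}\cf_j$, where $\cf'$ is the reduction of $\cf_i$ which adds $I$ and keeps $K$. We may regard $\delta_{F_{\cf'}}$ as a Hodge class on $F_{\cf'}\oplus\bigoplus_{j\in B}(-F_{\cf_j})$. By Lemma \ref{diagonal}, its ideal defines the locus where the two maps agree after composition with $\Def(\cf')\to\Def(F_{\cf'})$. This last map is a closed embedding, so the ideal defines the locus where the two maps agree.

Apply Proposition \ref{schiffer} once for each index outside $K$, with $\epsilon=1$ for the indices in $I$ and $\epsilon=0$ for the others. Its hypothesis holds at every step because $\cf_i$ is admissible. We obtain a Hodge class on $F_{\cf_i}\oplus\bigoplus_{j\in B}(-F_{\cf_j})$ which defines the same ideal on $\prod_j\Def(\cf_j)$. \qed

\section{Arithmetic with configurations in one variable}

For nonzero numbers $t_1,\dots,t_k$, write
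\[ [v;t_1,\dots,t_k]=(vx^d;\ t_1^{1/d}x,\dots,t_k^{1/d}x). \]
This configuration is admissible if and only if $v+\sum c_it_i\ne0$ for all $c_i\in C$. Its isomorphism class depends only on $(v:t_1:\cdots:t_k)$, and its deformation germ is the germ of ${\bf P}^k$ at this point. We call $[v]=[v;1]$ a {\em register}, with {\em coordinate} $v$. The reduction which adds $I$ and keeps one index $j$ is the register with coordinate $(v+\sum_{i\in I}t_i)/t_j$.

Let $T=(\C^n,o)$ be the germ at any point, with coordinates $\xi_1,\dots,\xi_n$. Fix rational numbers $\alpha_i$ with $\xi_i(o)+\alpha_i\notin-C$. Call the registers $[\xi_i(o)+\alpha_i]$ the {\em inputs}, and identify the product of their deformation germs with $T$ by the coordinates $\xi_i+\alpha_i$.

\begin{defi}
{\rm A diagram {\em over $T$} is a diagram of configurations in one variable which contains the inputs and whose solution space projects isomorphically onto $T$. A function on $T$ is {\em computable} if it is the coordinate of a register in some diagram over $T$.}
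\end{defi}

The union of two diagrams over $T$ along their inputs is again a diagram over $T$. We can also duplicate a register, by adding a copy and an identity arrow.

\begin{lem}
\label{rules}
Let $\psi_1,\psi_2,\psi_3$ be computable, with values $v_1,v_2,v_3$ at $o$. In each row below, suppose that the configuration on the left is defined and admissible. Then the function on the right is computable.
\[ \begin{array}{lll}
{\rm (S)} & [v_1;\,1,\,1] & \psi_1+1\\[2pt]
{\rm (A)} & [v_1;\,1,\,v_2-v_1,\,v_3-v_1]\qquad & \psi_2+\psi_3-\psi_1\\[2pt]
{\rm (M)} & [v_1;\,1,\,v_1/v_2,\,v_3-v_1] & \psi_2\psi_3/\psi_1
\end{array} \]
\end{lem}

\proof Add the configuration as a vertex, with arrows imposing the following equations:
\[ \begin{array}{llll}
{\rm (S)} & v/t_1=\psi_1, & v/t_2=\psi_1; & \\[2pt]
{\rm (A)} & v/t_1=\psi_1, & (v+t_2)/t_1=\psi_2, & (v+t_3)/t_1=\psi_3;\\[2pt]
{\rm (M)} & v/t_1=\psi_1, & v/t_2=\psi_2, & (v+t_3)/t_1=\psi_3.
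\end{array} \]
In each case the left-hand sides are local coordinates for the new vertex, so we still have a diagram over $T$. The required functions are $(v+t_2)/t_1$, $(v+t_2+t_3)/t_1$ and $(v+t_3)/t_2$, respectively. Each is the coordinate of a reduction, which we add as a new register. \qed

\begin{lem}
\label{constants}
Every rational constant $r>2\max_{c\in C}|c|$ is computable.
\end{lem}

\proof Work first over $(\C,r)$, with the single input $\xi$. By (S), all the functions $\xi+j$, $j=0,1,2,\dots$, are computable. Let $k$ be a large positive multiple of the numerator of $r$. Then
\[ r+c+c'\,\frac r{r+k}+c''k\ne0\qquad\hbox{for all }c,c',c''\in C. \]
So (M) applies to $\xi,\xi+k,\xi+k$ and computes $\xi+2k+k^2/\xi$. Join this register by an identity arrow to the register $\xi+2k+k^2/r$. The solution space becomes the reduced point $\xi=r$. The disjoint union of this diagram with any diagram over $T$ is a diagram over $T$, and it computes $r$. \qed

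\begin{prop}
\label{poly}
For every $p\in\Q[\xi_1,\dots,\xi_n]$, the function $p+r$ is computable for all sufficiently large rational $r$.
\end{prop}

\proof We first show that if $\psi$ is computable, then so is $\psi+r$ for all large rational $r$. Let $v=\psi(o)$, so that $v\notin-C$. We apply (A) to $r'$, $\psi$, $r'+r$, where $r'$ is a large rational constant. Admissibility means
\[ (1-c')r'+c+c'v+c''r\ne0\qquad\hbox{for all }c,c',c''\in C. \]
For $c'=1$ this holds when $r$ is large. For $c'\ne1$ it then holds when $r'$ is large.

Let ${\cal A}$ be the set of functions $\psi$ such that $\psi+r$ is computable for some, hence for all large, rational $r$. It contains $\Q$ and the $\xi_i$. We show that it is a ring.

The hypotheses of (A) and (M) define nonempty Zariski open sets of triples $(v_1,v_2,v_3)$. Indeed, the admissibility conditions hold near $(v,v,v)$ for large $v$. So if $\psi_1,\psi_2,\psi_3\in{\cal A}$, both rules apply to the functions $\psi_i+r_i$, for all large rational $r_1,r_2,r_3$ outside an algebraic surface.

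Rule (A) shows that ${\cal A}$ is an additive group. Rule (M), with $\psi_1=0$, shows that
\[ (\psi_2+r_2)(\psi_3+r_3)/r_1\in{\cal A}. \]
Take $\psi_3=0$, fix general $r_1,r_2$, and subtract the results for two values of $r_3$. This shows that ${\cal A}$ is a $\Q$-vector space. The displayed relation then gives $\psi_2\psi_3\in{\cal A}$. \qed

\begin{coro}
\label{scheme}
Let $Z$ be an affine scheme of finite type over $\Qb$, let $o\in Z(\C)$, and let $p_1,\dots,p_k$ be regular functions on $Z$. For all sufficiently large rational $r_1,\dots,r_k$, there is a diagram with solution space $(Z,o)$ in which the $p_j+r_j$ are the coordinates of distinct registers. Every vertex has the form $[v;t_1,\dots]$, where $v$ and the $t_i$ are regular on a Zariski neighbourhood of $o$.
\end{coro}

\proof The scheme $Z$ and the $p_j$ descend to an affine scheme $Z_0$ over a number field. Regarded as a scheme over $\Q$, it is the spectrum of an algebra $\Q[\xi]/\langle q_1,\dots,q_e\rangle$. The complex scheme $Z_\C$ is open and closed in $Z_0\otimes_\Q\C$, so the two have the same germ at $o$. Represent the $p_j$ by elements of $\Q[\xi]$. By Proposition \ref{poly}, we can compute the $p_j+r_j$, a large constant $r$, and the $q_i+r$. Now join each register $q_i+r$ to the register $r$ by an identity arrow. \qed

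\section{The universality theorem}

\begin{theo}
\label{main}
Fix $d\ge3$. Let $Z$ be a scheme of finite type over $\Qb$, let $o\in Z(\C)$, and let $g:Z\to U_N$ be a family of nonsingular forms of degree $d$, defined over $\Qb$. Then there are a family $h$ of nonsingular forms of degree $d$ over an \'etale neighbourhood of $o$, and a Hodge class $\lambda$ on $g_o\oplus h_o$, such that the classifying map of $g\oplus h$,
\[ (Z,o)\longrightarrow\Def(g_o\oplus h_o), \]
is an isomorphism onto the Hodge locus of $\lambda$.
\end{theo}

\proof We may assume that $Z$ is affine and, after adding a Fermat form to $g$, that $N\ge3$. By Theorems \ref{diagram} and \ref{single}, it suffices to construct a diagram with solution space $(Z,o)$ which has $(g_o;\emptyset)$ as a vertex, and for which the induced map $(Z,o)\to\Def(g_o)$ classifies $g$. The form $h$ is then the sum of all the other summands in Theorem \ref{single}. Only algebraic functions and $d$-th roots of units will occur, so $h$ will exist over an \'etale neighbourhood.

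The plan is to travel from a large multiple of the Fermat form $g_0=\sum x_j^d$ to the same multiple of $g$, in many small steps.

\medskip
{\sc Step 1.} Choose $g_1\in U_N(\Qb)$ such that the real segments $[g_0,g_1]$ and $[g_1,g_o]$ lie in $U_N$. This is possible because the forms which fail this condition make up a semialgebraic set of positive real codimension.

The $d$-th powers of the linear functions with nonzero rational coefficients span the space of forms. So we can write
\[ g_1-g_0=\sum_{i\in I_1}s_iL_i^d,\qquad g-g_1=\sum_{i\in I_2}s_iL_i^d. \]
Here $I_1$ and $I_2$ are disjoint finite sets, $L_i=\sum_jL_{ij}x_j$ with $L_{ij}\in\Q^*$, and the $s_i$ are regular functions on $Z$. Repeating some of the $L_i$ if necessary, we may assume that $s_i(o)\ne0$ for all $i$. Choose roots $s_i^{1/d}$ on $(Z,o)$, and put $l_i=s_i^{1/d}L_i$.

Let $M$ be a large integer. By Corollary \ref{scheme}, there is a diagram with solution space $(Z,o)$ which contains $N$ registers with coordinate $M$, and registers with coordinates $M+d^Ns_iL_{ij}^d$. We will enlarge it without changing its solution space. We describe each new vertex by a family of configurations over $(Z,o)$; the vertex itself is the member at $o$.

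\medskip
{\sc Step 2.} Add the vertex
\[ {\bf a}=\bigl(Mg_0;\ x_1,\dots,x_N,\ (l_i\circ\zeta)_{i\in I_1\cup I_2,\ \zeta\in\mu_d^N}\bigr). \]
It is admissible for large $M$. Here and in Step 3, we use the slice on which the first $N$ linear functions are $x_1,\dots,x_N$.

The group $\mu_d^N$ acts on ${\bf a}$ by automorphisms. Add these as arrows from ${\bf a}$ to itself. They cut out the deformations
\[ \Bigl(\sum_jv_jx_j^d;\ x_1,\dots,x_N,\ (l_i'\circ\zeta)_{i,\zeta}\Bigr),\qquad l_i'=\sum_ja_{ij}x_j. \]
We have
\[ \sum_{\zeta\in\mu_d^N}(l_i'\circ\zeta)^d=d^N\sum_ja_{ij}^d\,x_j^d. \]
Consider the reductions which keep only $x_1,\dots,x_N$. If we add nothing, we get $\bigoplus_j[v_j]$. If we add the whole orbit of $l_i'$, we get $\bigoplus_j[v_j+d^Na_{ij}^d]$. Arrows to the registers of Step 1 therefore impose
\[ v_j=M,\qquad a_{ij}^d=s_iL_{ij}^d. \]
Since $s_iL_{ij}^d$ is a unit, these equations have exactly one solution over $(Z,o)$ with the given value at $o$, namely $l_i'=l_i$.

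\medskip
{\sc Step 3.} Put
\[ h_n=\begin{cases}Mg_0+n(g_1-g_0), & 0\le n\le M,\\ Mg_1+(n-M)(g-g_1), & M\le n\le2M.\end{cases} \]
Write $x$ for the list $x_1,\dots,x_N$ and $l$ for the list of all the $l_i$. Add the vertices
\[ {\bf b}_n=(h_n;\,x,l)\quad(0\le n\le 2M),\qquad{\bf b}_n'=(h_n;\,x,l,l)\quad(0\le n<2M). \]
At $o$, the forms $h_n/M$ lie on two fixed compact segments in $U_N$. The linear functions do not depend on $M$. So all these vertices are admissible when $M$ is large.

The configuration ${\bf b}_0$ is a reduction of ${\bf a}$, and we add the corresponding arrow. From ${\bf b}_n'$ we draw three arrows. The first two go to ${\bf b}_n$: they add nothing, and keep $x$ and one of the two copies of $l$. They determine the deformation of ${\bf b}_n'$ from that of ${\bf b}_n$, and impose no other condition. The third arrow goes to ${\bf b}_{n+1}$. It keeps $x$ and the first copy of $l$. From the second copy it adds $I_1$ if $n<M$, and $I_2$ if $n\ge M$. It determines the deformation of ${\bf b}_{n+1}$.

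By induction, the solution space is still $(Z,o)$, and it carries the displayed families.

Finally, $h_{2M}=Mg$. The reduction of ${\bf b}_{2M}$ which adds and keeps nothing is isomorphic to $(g;\emptyset)$, by a rescaling of the variables. We add this vertex and this arrow. \qed

Taking a constant family $g$, we obtain Murphy's law in an exact form.

\begin{coro}
\label{murphy}
Fix $d\ge3$. The germ at a complex point of any scheme of finite type over $\Qb$ is isomorphic to the Hodge locus of a primitive Hodge class in the Kuranishi space of a smooth hypersurface of degree $d$.
\end{coro}

\begin{exam}
{\rm For every $k\ge1$, some smooth cubic hypersurface has a Hodge class with Hodge locus ${\rm Spec}\,\C[t]/\langle t^k\rangle$. This class survives to order $k-1$ in one direction, but it survives along no curve in the moduli space.}
\end{exam}

\section{Fields of definition and birational types}

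We use two results on absolute Hodge classes. The first is Deligne's Principle B \cite[Theorem 2.12]{deligne}: in a smooth projective family over a smooth connected variety, a global flat section which is absolute Hodge at one point is absolute Hodge at every point. The second is that every Hodge class on a Fermat hypersurface is absolute Hodge \cite[6.26, 6.27]{DM}.

\begin{prop}
\label{absolute}
The class $\lambda$ constructed in Theorem \ref{main} is absolute Hodge.
\end{prop}

\proof Call a Hodge class $\gamma$ on $f$ {\em elementary} if there is a family of nonsingular forms over a smooth connected variety $B$ with the following properties. It passes through $f$ at a point $b_0$, it contains a form equivalent to a Fermat form, and $I(\gamma)$ pulls back to zero on $(B,b_0)$.

In this case all determinations of $\gamma$ over $B$ are Hodge classes. They lie in a lattice and have the same norm, so the Hodge--Riemann relations show that the monodromy orbit is finite. Thus $\gamma$ is a global flat section on a finite \'etale cover of $B$. By the two results above, it is absolute Hodge.

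The classes $\theta_j$ are elementary, with $B$ a point. The classes $\delta_f$ are elementary, with $B=U_N$. Products and linear changes of variables preserve this property. So does the operation $\gamma\mapsto\widetilde\gamma$ of Proposition \ref{schiffer}. Indeed, if the family $(f_b)_{b\in B}$ works for $\gamma$, use the pairs $(f_b-\epsilon l^d,l)$ which satisfy the hypothesis of that proposition. They form an open subset of the product of $B$ with a vector space, and this subset contains $B\times0$.

By construction, $\lambda$ is a sum of elementary classes. \qed

Call a Hodge class {\em rigid} if its Hodge locus is a reduced point. We will use Harrison's theorem \cite{harrison}: a nonsingular form of degree at least $3$ is a direct sum of indecomposable forms, which are unique up to order and equivalence.

\begin{theo}
\label{belyi}
For a nonsingular complex form $g$ of degree $d\ge3$, the following are equivalent.
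\begin{enumerate}
\item The form $g$ is equivalent to a form with coefficients in $\Qb$.
\item There is a nonsingular form $h$ of degree $d$ such that $g\oplus h$ has a rigid absolute Hodge class.
\end{enumerate}
\end{theo}

\proof The first condition implies the second by Theorem \ref{main}, applied to a point, and Proposition \ref{absolute}.

Conversely, suppose that $F=g\oplus h$ has a rigid absolute Hodge class. For $\tau\in{\rm Aut}(\C)$, the conjugate class on $F^\tau$ is a Hodge class. It is rigid, because by Remark \ref{usual} and (\ref{deriv}) the tangent space of a Hodge locus is computed by cup products in algebraic de Rham cohomology.

Only countably many equivalence classes of forms have a rigid Hodge class. Indeed, they are isolated points of countably many analytic subsets in countably many slices. By Harrison's theorem, the forms $g^\tau$ therefore fall into countably many equivalence classes. So the image of $g$ in the geometric quotient $U_N/GL_N$, which is a variety over $\Q$, has a countable orbit under ${\rm Aut}(\C)$. Hence this image is a $\Qb$-point, and the fibre over it has a $\Qb$-point. \qed

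By \cite{CDK}, each branch of a Hodge locus maps onto a branch of an irreducible algebraic subvariety of the coarse moduli space $U_N/GL_N$. We call these subvarieties the {\em components of the Hodge locus}.

\begin{theo}
\label{birational}
Fix $d\ge3$. Every irreducible variety $Z$ over $\Qb$ is birational over $\C$ to a component of the Hodge locus in the moduli space of smooth hypersurfaces of degree $d$ and of some even dimension.
\end{theo}

\proof We may assume that $Z$ is smooth and affine. Fix a point $o$ and coordinates $\xi_i$ as in the proof of Corollary \ref{scheme}.

Let $\chi(v)$ be the equivalence class of $F_{[v]}$. By Lemma \ref{fixed}, $\chi$ is a nonconstant morphism from $\C\setminus(-C)$ to a moduli space. So the pairs $(v,v')$ with $\chi(v)=\chi(v')$ lie on a plane curve. Let $x\ne x'$ be two points of $Z$, say with $\xi_i(x)\ne\xi_i(x')$. The pairs
\[ (c\,\xi_i(x)+r,\ c\,\xi_i(x')+r), \]
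with $c\in\Q$ and $r\in\Q$ large in terms of $c$, are Zariski dense in the plane. Hence there is a computable polynomial $p$ such that $\chi\circ p$ separates $x$ and $x'$. By noetherian induction, there are computable polynomials $p_1,\dots,p_k$ such that $(\chi\circ p_j)_j$ is generically injective on $Z$.

Take a diagram as in Corollary \ref{scheme} containing the registers $p_j$. Let $B$ be an integer larger than the total number of variables in the forms attached to its vertices. Add $B^j$ duplicates of the register $p_j$, for $1\le j\le k$. Now apply Theorems \ref{diagram} and \ref{single}.

The resulting form $F_x$ depends, up to equivalence, only on the point $x\in Z$ and not on the choice of $d$-th roots. So $x\mapsto F_x$ is a rational map from $Z$ to a moduli space. The germ $(Z,o)$ is a whole Hodge locus, so the closure of the image is a component of the Hodge locus.

It remains to see that this map is generically injective. Consider an indecomposable form in at least two variables. Its multiplicity in $F_x$ is
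\[ 2d\,(n_0+n_1B+\cdots+n_kB^k),\qquad 0\le n_j<B, \]
where $n_j$, for $j\ge1$, is its multiplicity in $F_{[p_j(x)]}$. Thus $F_x$ determines all the $n_j$. The number of summands of $F_{[p_j(x)]}$ in one variable is then fixed by its total number of variables. So $F_x$ determines every $\chi(p_j(x))$, and hence determines a general $x$. \qed

\begin{rem}
{\rm If Hodge classes are absolute Hodge, in particular if the Hodge conjecture holds, then all components of the Hodge locus are defined over $\Qb$ \cite{voisin.abs}. Under this assumption, Theorem \ref{birational} gives the complete list of their birational types in each degree $d\ge3$.}
\end{rem}

\begin{rem}
{\rm Our results have two limitations. First, the dimension of the hypersurface depends on $Z$ and $g$ and is very large, so we learn nothing about any one fixed moduli space. Second, we have shown that $\lambda$ is absolute Hodge, but not that it is algebraic. The main missing step is to represent the classes $\widetilde\gamma$ of Proposition \ref{schiffer} by algebraic cycles when $\gamma$ is algebraic.}
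\end{rem}

\end{document}
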